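# Sharp asymptotics of the exit point density for irreversible diffusions: shadows and caustics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exit of the diffusion $dX_t=b(X_t)\,dt+\sqrt h\,dB_t$ from a smooth bounded domain containing one stable equilibrium, starting from the quasi-stationary distribution. The drift need not be a gradient, and it may point in any direction on the boundary. We compute the exit point density up to a factor $1+o(1)$, as $h\to0$, in two regimes. When the most likely path to the exit point creeps along the boundary and is non-degenerate, the Eyring–Kramers formula fails. We find the law that replaces it, with all its constants: it contains a factor $\exp(-\Theta h^{-1/3})$ and a power of $h^{1/6}$. When the most likely paths stay inside the domain until a transversal exit, the density is a finite-dimensional Laplace integral with a positive amplitude, however degenerate these paths are. As a consequence, the exit distribution always has a limit when the drift and the boundary are real-analytic.

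## 1. Motivation and presentation of the results

Kinetic Monte Carlo models replace a metastable diffusion by a jump process. They need a rate for every exit channel, including the unlikely ones, and these rates are usually taken from the Eyring–Kramers formula. Di Gesù, Lelièvre, Le Peutrec and Nectoux [DLLN] justified this practice for a gradient drift that points inward on the whole boundary. We ask what the rates are for a general drift and a general smooth state.

Section 1.1 introduces the exit event and Section 1.2 reviews the literature. The results are stated in Section 1.3 and discussed in Section 1.4. Section 1.5 outlines the proofs.

### 1.1 The exit event and the quasi-stationary distribution

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set of class $C^\infty$, with unit outward normal $n$. Let $b$ be a smooth vector field, which we may take compactly supported, and let
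$$dX_t=b(X_t)\,dt+\sqrt h\,dB_t,\qquad \tau=\inf\{t: X_t\notin\Omega\}.\tag{1}$$
The quasi-stationary distribution is $\nu_h=\rho_h\,dx$, where $\rho_h>0$ is the principal eigenfunction [Pi]:
$$\tfrac h2\Delta\rho_h-\operatorname{div}(b\rho_h)=-\lambda_h\rho_h\ \text{ in }\Omega,\qquad \rho_h|_{\partial\Omega}=0,\qquad \int_\Omega\rho_h=1.\tag{2}$$
If $X_0\sim\nu_h$, then $\tau$ is exponential with parameter $\lambda_h$ and independent of $X_\tau$. The density of $X_\tau$ is $k_h/\lambda_h$, where
$$k_h=-\tfrac h2\,\partial_n\rho_h,\qquad \lambda_h=\int_{\partial\Omega}k_h.\tag{3}$$
The exit through $\Sigma\subset\partial\Omega$ is therefore exactly a Markov jump of rate $\int_\Sigma k_h$. An Eyring–Kramers formula is an equivalent of this rate of the form $Ch^{\varrho}e^{-E/h}$.

### 1.2 Review of the literature

**Gradient drifts.** For $b=-\nabla f$ and $\partial_nf>0$, the rates through the local minima of $f|_{\partial\Omega}$ are computed in [DLLN], under conditions on Agmon distances and on the depth of the well. Saddle points of $f$ on the boundary are treated in [LLN]. Both works use Witten Laplacians, and hence reversibility.

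**Irreversible drifts.** Large deviations give the exponential order of the rates, and they locate the exit when the quasi-potential has a single minimum on $\partial\Omega$ [FW]. Prefactors were derived formally in [MS, BR]. Day [D2] expressed the exit distribution, up to an additive $o(1)$, through the invariant density. That density has an expansion where the quasi-potential is smooth [Sh, Mi].

The closest sharp result we know is due to Le Peutrec, Michel and Nectoux [LMN]. It expands the mean exit time when $b$ has a smooth orthogonal decomposition and the minima on the boundary are non-degenerate. In general the quasi-potential is not smooth, because optimal paths focus and form caustics [MaSt]. Moreover, the optimal path to a high exit point may be obstructed by the boundary itself.

**Diffraction.** Obstructed paths resemble the creeping rays of Keller [Ke]. For the heat kernel behind a convex obstacle, Buslaev [Bu] predicted a correction $\exp(-ct^{-1/3})$; see Ikeda and Kusuoka [IK] and Hargé [Ha]. Hsu [Hs] obtained the prefactor for the Neumann kernel between two boundary points of a strictly convex body. The underlying one-dimensional model is Brownian motion above a parabola [Gr, FS]; see also [MeSm]. We know of no sharp asymptotics of this kind for the metastable exit problem.

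### 1.3 Statement of the main results

#### 1.3.1 Hypotheses and rays

We assume the following throughout.

- **[H1]** $b$ vanishes at some $x_0\in\Omega$, and the eigenvalues of $Db(x_0)$ have negative real parts.
- **[H2]** Every solution of $\dot x=b(x)$ that stays in $\overline\Omega$ for all $t\ge0$ converges to $x_0$.

It is convenient to run paths backwards, from the exit point to $x_0$. Set
$$S_t(\gamma)=\frac12\int_0^t|\dot\gamma+b(\gamma)|^2,\qquad V(y)=\inf S_\infty(\gamma),\tag{4}$$
where the infimum is over absolutely continuous paths in $\overline\Omega$ with $\gamma_0=y$ and $\gamma_\infty=x_0$. A minimizer is called a *ray* from $y$. Its momentum is $p=-\dot\gamma-b(\gamma)$.

We use two standard facts. First, $V$ is Lipschitz and positive away from $x_0$. Near $x_0$ it is smooth, $\nabla^2V(x_0)>0$,
$$\tfrac12|\nabla V|^2+b\cdot\nabla V=0,\tag{5}$$
and the rays are the integral curves of $-b-\nabla V$ [DD, Pe]. There, the graph of $\nabla V$ is the unstable manifold of $(x_0,0)$ for the Hamiltonian $\frac12|p|^2+b\cdot p$. In particular, $V$ is analytic near $x_0$ if $b$ is.

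Second, a path in $\overline\Omega$ that avoids a given neighborhood of $x_0$ during a time $t$ has action at least $ct-C$. Indeed, by [H2] and compactness, paths of zero action avoid this neighborhood only for a bounded time, and the action is lower semicontinuous. It follows that rays exist, and that they converge to $x_0$ uniformly.

We fix a small neighborhood $D$ of $x_0$, specified in Lemma 5, and a time $T$ after which all rays lie in a fixed compact subset of $D$. Then
$$V(y)=\min\{S_T(\gamma)+V(\gamma_T):\ \gamma_0=y,\ \gamma([0,T])\subset\overline\Omega\},\tag{6}$$
and the minimizers are the restrictions of the rays.

Differentiating (5) twice shows that $\frac12\Delta V+\operatorname{div}b$ vanishes at $x_0$. We can therefore define a smooth function on $D$ by integrating along the ray from $y$:
$$R(y)=\sqrt{\det\nabla^2V(x_0)}\;\exp\Big(-\int_0^\infty\big(\tfrac12\Delta V+\operatorname{div}b\big)(\gamma_t)\,dt\Big).\tag{7}$$

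#### 1.3.2 Regular rays

Let $r$ be a smooth function, positive in $\Omega$ and equal to the signed distance to $\partial\Omega$ near $\partial\Omega$. Let $\gamma$ be a ray from $z\in\partial\Omega$. We consider three conditions.

- **[R1]** $\gamma$ is $C^1$, and $\{t:\gamma_t\in\partial\Omega\}=\{0\}\cup\mathcal C$. Here $\mathcal C$ is a union of $m\ge0$ *arcs* $[\alpha_i,\beta_i]$ with $0\le\alpha_1<\beta_1<\alpha_2<\dots<\beta_m$. If $0\notin\mathcal C$, then $\dot\gamma_0\cdot n<0$.

Under [R1], $\gamma$ is piecewise smooth and satisfies the Euler–Lagrange equation
$$\dot p=Db(\gamma)^{\top}p+\mu\,\nabla r(\gamma).\tag{8}$$
The *pressure* $\mu$ vanishes outside $\mathcal C$. Differentiating $r(\gamma)=0$ twice gives, on $\mathcal C$,
$$\mu=\nabla^2r(\dot\gamma,\dot\gamma)+\nabla r\cdot\big[(Db^\top-Db)\dot\gamma+Db^\top b\big].\tag{9}$$

- **[R2]** $\mu>0$ on $\mathcal C$.

Let $E_t$ be the tangent space $T_{\gamma_t}\partial\Omega$ if $t\in\mathcal C$, and $\mathbb R^d$ otherwise. A variation $\eta\in H^1$ is *admissible* if $\eta_t\in E_t$ for all $t$. The second variation is
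$$\mathcal I_t(\eta)=\int_t^T\Big(|\dot\eta+Db\,\eta|^2-p\cdot D^2b(\eta,\eta)-\mu\,\nabla^2r(\eta,\eta)\Big)+\nabla^2V(\gamma_T)(\eta_T,\eta_T).\tag{10}$$

- **[R3]** $\mathcal I_0(\eta)>0$ for every non-zero admissible $\eta$ with $\eta_0=0$.

**Definition 1.** A ray is *regular* if it satisfies [R1]–[R3]. A point $z\in\partial\Omega$ is *illuminated* if every ray from $z$ satisfies [R1] with $\mathcal C=\emptyset$.

For a regular ray, define a quadratic form on $E_t$ by
$$P_t(v,v)=\min\{\mathcal I_t(\eta):\eta\text{ admissible},\ \eta_t=v\}\quad(t\le T),\qquad P_t=\nabla^2V(\gamma_t)\quad(t\ge T).$$
It plays the role of the Hessian of $V$ along the ray. By (5), neither $P_t$ nor [R3] depends on $T$.

Let $a_1<0$ be the largest zero of the Airy function $\operatorname{Ai}$, and put
$$\mathsf a=2^{-1/3}|a_1|,\qquad \kappa=\frac{2^{-1/6}}{\operatorname{Ai}'(a_1)},$$
$$\Theta(\gamma)=\mathsf a\int_{\mathcal C}\mu_t^{2/3}\,dt,\qquad \sigma_t=\tfrac12\operatorname{tr}_{E_t}\!\big(P_t+Db(\gamma_t)\big)+\tfrac12\operatorname{div}b(\gamma_t).\tag{11}$$
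Let $j$ be the number of arcs with $\alpha_i>0$. The function $\sigma$ has a logarithmically divergent integral to the left of each such $\alpha_i$. Its finite part is
$$\mathrm{f.p.}\!\int\sigma=\lim_{\varepsilon\to0}\Big(\int_{t\notin\bigcup_i(\alpha_i-\varepsilon,\alpha_i)}\sigma_t\,dt+\frac j2\ln\varepsilon\Big).$$
The proof will show that this limit exists. Finally, set
$$\mathcal A(\gamma)=\sqrt{\det\nabla^2V(x_0)}\;\exp\Big(-\mathrm{f.p.}\!\int_0^\infty\sigma\Big),\tag{12}$$
$$\mathcal B_h(\gamma)=\mathcal B^0_h\prod_{i:\,\alpha_i>0}\frac{\kappa^2\,h^{1/6}}{\sqrt{2\pi}\,(\mu_{\alpha_i}\mu_{\beta_i})^{1/6}},\qquad 
\mathcal B_h^0=\begin{cases}|\dot\gamma_0\cdot n|&\text{if }0\notin\mathcal C,\\[2pt] \kappa\,h^{1/3}\,(\mu_0/2)^{1/2}\,\mu_{\beta_1}^{-1/6}&\text{if }0\in\mathcal C.\end{cases}\tag{13}$$

#### 1.3.3 Main results

**Theorem 1.** *Assume that there are finitely many rays from $z\in\partial\Omega$, all regular. Then, as $h\to0$,*
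$$k_h(z)=\frac{e^{-V(z)/h}}{(2\pi h)^{d/2}}\sum_{\gamma}\mathcal A(\gamma)\,\mathcal B_h(\gamma)\,\exp\Big(-\frac{\Theta(\gamma)}{h^{1/3}}\Big)\,(1+o(1)).\tag{14}$$

Integrating near a non-degenerate exit channel gives its rate.

**Corollary 2.** *Assume that there is a single ray from $z$, that it is regular with $0\notin\mathcal C$, and that $p_0$ is normal to $\partial\Omega$. Assume that $\mathsf H=P_0+(p_0\cdot n)\nabla^2r(z)$ is positive definite on $T_z\partial\Omega$. Then, for every sufficiently small neighborhood $\Sigma$ of $z$ in $\partial\Omega$,*
$$\int_\Sigma k_h=\frac{\mathcal A(\gamma)\,\mathcal B_h(\gamma)}{\sqrt{2\pi h\,\det\mathsf H}}\,\exp\Big(-\frac{V(z)}h-\frac{\Theta(\gamma)}{h^{1/3}}\Big)(1+o(1)).\tag{15}$$

The prefactor in (15) is a constant times $h^{-1/2+j/6}$. This rate has the Eyring–Kramers form if and only if $j=0$.

At illuminated points, neither [R3] nor the finiteness of the set of rays is needed. For $z\in\partial\Omega$ and $\xi\in\mathbb R^d$, define the continuous function
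$$W(z,\xi)=\min\big\{S_T(\gamma)+V(\gamma_T)+\tfrac12|\gamma_T-\xi|^2:\ \gamma_0=z,\ \gamma([0,T])\subset\overline\Omega\big\}.\tag{16}$$
By (6), $\min_\xi W(z,\xi)=V(z)$.

**Theorem 2.** *Let $K$ be a compact set of illuminated points, and let $\mathcal M=\{(z,\xi):z\in K,\ W(z,\xi)=V(z)\}$. On a neighborhood $\mathcal U$ of $\mathcal M$ in $\partial\Omega\times\mathbb R^d$, the minimizer $\gamma$ in (16) is unique. Both $W$ and*
$$A(z,\xi)=|\dot\gamma_0\cdot n|\;R(\gamma_T)\,\exp\Big(-\int_0^T\sigma_t\,dt\Big)>0$$
*are smooth on $\mathcal U$. Here $\sigma$ is defined by (10)–(11), with $\nabla^2V+\mathrm{Id}$ in place of $\nabla^2V$. If $\chi\in C_c^\infty(\mathcal U;[0,1])$ equals $1$ near $\mathcal M$, then, uniformly for $z$ in a neighborhood of $K$,*
$$k_h(z)=(2\pi h)^{-d}\int\chi(z,\xi)\,A(z,\xi)\,e^{-W(z,\xi)/h}\,d\xi\;(1+o(1)).\tag{17}$$

The global minima of $V|_{\partial\Omega}$ are always illuminated (Section 5.3). Theorem 2 therefore determines $\lambda_h$, and the exit distribution in total variation, under [H1] and [H2] alone.

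**Corollary 3.** *Assume that $b$ is real-analytic near $\overline\Omega$ and that $\partial\Omega$ is real-analytic. Then the law of $X_\tau$ under $\nu_h$ converges weakly as $h\to0$. Moreover, there are $C>0$, $\varrho\in\mathbb Q$ and an integer $N\ge0$ such that*
$$\lambda_h\sim C\,h^{\varrho}\,|\ln h|^N\exp\big(-h^{-1}\min_{\partial\Omega}V\big).$$

If $b\cdot n<0$ on $\partial\Omega$, then the exit law from any fixed $x\in\Omega$ has the same limit, by the leveling estimate of [Ei]. In that case one also has $\mathbb E_x\tau\sim1/\lambda_h$ [D1].

### 1.4 Discussion

**The reversible case.** Let $b=-\nabla f$ with $\partial_nf>0$. The ray from $z$ is the path of steepest descent. It is regular, with $\mathcal C=\emptyset$, $P_t=2\nabla^2f(\gamma_t)$ and $\sigma=0$. Formula (15) then reduces to the leading term of the rates of [DLLN].

**A shadow cast by a straight boundary.** In the plane, let $b(x)=-x+Jx$, where $J(x_1,x_2)=(-x_2,x_1)$. Near $x_0=0$ one has $V=|x|^2$, and the rays are the spirals $\dot\gamma=-\gamma-J\gamma$. Fix $s<-1$. Let $\Omega\subset\{x_2<1\}$ contain $\{|x|\le\sqrt2,\ x_2<1\}$, and let its boundary contain a neighborhood of $[s,-1]\times\{1\}$ in the line $\{x_2=1\}$.

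Consider the path that starts at $(s,1)$, follows this line with velocity $\dot x_1=\sqrt{2(1+x_1^2)}$ until $(-1,1)$, and then follows the spiral. It is $C^1$, and it solves (8) with $\mu=2\dot x_1-2>0$ on the line. The action is strictly convex and the half-plane is convex, so this path is the only ray from $(s,1)$. Condition [R3] is immediate, since $D^2b=0$ and $\nabla^2r=0$. Theorem 1 gives
$$k_h(s,1)\sim C(s)\,h^{-2/3}\exp\Big(-\frac{V(s,1)}h-\frac{\mathsf a}{h^{1/3}}\int_s^{-1}\frac{\big(2\sqrt{2+2u^2}-2\big)^{2/3}}{\sqrt{2+2u^2}}\,du\Big).$$

**A channel that violates the Eyring–Kramers law.** Extend this ray backwards for a short time by solving (8) with $\mu=0$. It now starts at a point $z\in\Omega$, and by convexity it is the only ray from $z$. Remove from $\Omega$ the closed disc of small radius $\epsilon$ centered at $z+\epsilon p_0/|p_0|$.

Conservation of $\frac12|p|^2+b\cdot p=0$ gives $p_0\cdot\dot\gamma_0=-\frac12|p_0|^2<0$, so the ray leaves the disc transversally. Convexity gives $V(y)\ge V(z)+p_0\cdot(y-z)$, so $z$ is the only minimum of $V$ on the circle. Finally, $\mathsf H=P_0+|p_0|/\epsilon>0$. Corollary 2 applies with $j=1$, and Lemma 4 below shows that the rest of the circle is negligible. The rate of absorption by the disc is thus equivalent to
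$$Ch^{-1/3}\exp\big(-V(z)/h-\Theta/h^{1/3}\big),\qquad\Theta>0.$$
An Arrhenius extrapolation of this rate, as in temperature accelerated dynamics [SV], misses a divergent term in the exponent.

**What is not proved.** Outside the illuminated set, we only treat regular rays. This excludes isolated grazing contacts, vanishing pressure, and caustics in the shadow. We do not prove that regularity is generic. Hypothesis [H2] excludes saddle points in $\overline\Omega$. Our remainders are $o(1)$, whereas [DLLN] obtains $O(h)$ in its setting.

### 1.5 Strategy of the proofs and outline

Section 2 reduces the problem to a Feynman–Kac expectation on $[0,T]$. The difficulty is that two scales interact near a creeping ray. Tangential fluctuations have size $h^{1/2}$, while the distance to the boundary has size $h^{2/3}$. Separating them by Hölder's inequality would lose a factor $e^{\varepsilon h^{-1/3}}$, and with it the prefactor.

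We therefore choose a change of measure under which the normal coordinate is *exactly* a Brownian motion along the whole ray, and whose density contains no stochastic integral. The singular part of the expectation then factors out as a one-dimensional quantity, which is computed in Section 3. Normal coordinates and a functional of this type already appear in [IK, Hs]. The remaining factor is treated in Section 4 by Laplace's method for Gaussian measures, as in [ER, BA], but under a tilted law.

Section 5 concludes. The extra variable $\xi$ in Theorem 2 is a variant of Molchanov's device for the heat kernel at the cut locus [Mo]. Neel [Ne] combined that device with resolution of singularities.

Below, $c$ and $C$ are positive constants independent of $h$, and $\|\cdot\|$ is the supremum norm on $[0,T]$.

## 2. Reduction to a bounded time interval

Let $dY_t=-b(Y_t)\,dt+\sqrt h\,dB_t$, and let $\tau_Y$ be its exit time from $\Omega$. By (2) and Itô's formula,
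$$\rho_h(y)=e^{\lambda_ht}\,\mathbb E_y\Big[e^{-\int_0^t\operatorname{div}b(Y)}\,\rho_h(Y_t);\ \tau_Y>t\Big].\tag{18}$$
We use the large deviation upper bound in the following form [FW; DZ, §4.3 and §5.6]. If $\mathcal F$ is a closed set of paths $[0,t]\to\overline\Omega$, $\psi$ is continuous and $y_h\to y$, then
$$\limsup_{h\to0}h\ln\mathbb E_{y_h}\big[e^{-\psi(Y_t)/h};\,Y\in\mathcal F\big]\le-\inf_{\gamma\in\mathcal F,\ \gamma_0=y}\big(S_t(\gamma)+\psi(\gamma_t)\big).\tag{19}$$

**Lemma 4.** *For small $h$:*

1. *$\rho_h\le Ch^{-d}$, and $|\nabla\rho_h(y)|\le Ch^{-1}\sup_{B(y,h)\cap\Omega}\rho_h$.*
2. *$\rho_h(z-\theta h\,n(z))=2\theta\,(1+O(\theta))\,k_h(z)$, uniformly in $z\in\partial\Omega$, $\theta\in(0,1]$ and $h$.*
3. *$\rho_h$ and $k_h$ are uniformly bounded by $e^{-(V-o(1))/h}$. In particular, $\lambda_h\le e^{-c/h}$.*

*Proof.* The eigenvalue $\lambda_h$ is at most the principal eigenvalue in $B(x_0,\sqrt h)$, which is bounded by scaling. After a dilation by $1/h$, equation (2) is thus uniformly elliptic, with bounded smooth coefficients, in a uniformly smooth domain. Item 1 follows from the local $L^1$–$L^\infty$ and Schauder estimates [GT].

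The Carleson estimate [BCN], Harnack's inequality and Hopf's lemma give
$$\sup_{B(z,2h)\cap\Omega}\rho_h\le C\rho_h(z-hn)\le Ch\,|\partial_n\rho_h(z)|.$$
By the Schauder estimate, $|\nabla^2\rho_h|\le Ch^{-1}|\partial_n\rho_h(z)|$ in $B(z,h)\cap\Omega$. Taylor's formula gives item 2.

Fix $\varepsilon>0$. For $t$ large, every path in $\overline\Omega$ with $S_t\le\max V$ enters $\{V<\varepsilon\}$ before time $t$. Hence every path in $\overline\Omega$ starting at $y$ has $S_t\ge V(y)-\varepsilon$. Item 3 follows from (18), item 1, and (19) with $\psi=0$. ∎

The next lemma is the analogue for $\rho_h$ of the local expansion of the invariant density in [Sh, Mi].

**Lemma 5.** *On a neighborhood $D$ of $x_0$, uniformly,*
$$\rho_h=(2\pi h)^{-d/2}\,R\,e^{-V/h}\,(1+O(h)).\tag{20}$$

*Proof.* By (5) and (7), the function $w=\rho_he^{V/h}/R$ solves $\frac h2\Delta w+b_h\cdot\nabla w+c_hw=0$ near $x_0$, where
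$$b_h=-b-\nabla V+h\nabla R/R,\qquad c_h=\lambda_h+h\Delta R/(2R).$$
Thus $|c_h|+|\nabla c_h|\le Ch$. By Lemma 4, $w+|\nabla w|\le e^{o(1)/h}$.

Let $H=\nabla^2V(x_0)$. Differentiating (5) twice at $x_0$ gives $H(Db+H)+(Db+H)^\top H=H^2$. So $b_h$ is uniformly contracting for the norm $(x\cdot Hx)^{1/2}$, on a small ball $D'$ centered at $x_0$ for this norm. Let $D$ be the ball of half the radius.

Run two diffusions with drift $b_h$ and the same noise, one from $y\in D$ and one from $x_0$. Stop them at time $1/h$, or earlier if one of them leaves $D'$. The latter event has probability at most $e^{-c/h}$. At time $t$, their distance is at most $Ce^{-ct}$. Their Feynman–Kac weights $\exp\int c_h$ are therefore bounded, and the ratio of these weights is $1+O(h)$. The values of $w$ at their positions at time $1/h$ differ by $O(e^{-c/h})$. Consequently,
$$w(y)=(1+O(h))\,w(x_0)+O(e^{-c/h}).$$
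The mass of $\rho_h$ outside $D$ is exponentially small by Lemma 4. The normalization in (2) and Laplace's method then give $w(x_0)=(2\pi h)^{-d/2}(1+O(h))$. ∎

## 3. A one-dimensional problem

Put $\ell=h^{1/3}$. Consider the Dirichlet operator $-\frac12\partial_s^2+\mu s$ on $(0,\infty)$, for a constant $\mu>0$. It has discrete spectrum and lowest eigenvalue $\mathsf a\mu^{2/3}$. Its normalized ground state is
$$e_\mu(s)=\mu^{1/6}e_1(\mu^{1/3}s),\qquad e_1(s)=\frac{2^{1/6}\operatorname{Ai}(2^{1/3}s+a_1)}{\operatorname{Ai}'(a_1)}.$$
In particular, $e_\mu'(0)=\sqrt{2\mu}$.

### 3.1 Junctions and arcs

Let $F_\mu(s)=\mathbb P(s+B_u+\mu u^2/2>0\text{ for all }u\ge0)$. The following computation is in the spirit of [Gr].

**Lemma 6.** $\int_0^\infty e_\mu F_\mu=\kappa\,\mu^{-1/6}$.

*Proof.* By scaling, we may take $\mu=1$. By the Cameron–Martin formula, the probability of survival up to time $t$ is
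$$F^t(s)=e^{-t^3/6}\,\mathbb E_s\big[e^{tB_t-\int_0^tB};\ B>0\text{ on }[0,t]\big].$$
The killed semigroup is symmetric, so
$$\int_0^\infty e_1F^t=e^{-t^3/6-\mathsf at}\int_0^\infty e_1(s)e^{ts}\,ds=\kappa\,e^{-t^3/6}\int_{a_1}^\infty\operatorname{Ai}(u)\,e^{2^{-1/3}tu}\,du.$$
The integral over all of $\mathbb R$ equals $e^{t^3/6}$, and the part $u<a_1$ is bounded as $t\to\infty$. Letting $t\to\infty$ gives the result. ∎

Now let $\mu$ be a positive smooth function on $[\alpha,\beta]$. Consider a Brownian motion of variance $1/\ell$ per unit time, killed at $0$ and at rate $\mu_ts/\ell$. Let $K_{t,t'}(s,s')$ be its transition density, multiplied by $\exp(\mathsf a\ell^{-1}\int_t^{t'}\mu^{2/3})$. Adiabatic estimates of the following type are used in [MZ].

**Lemma 7.**

1. *$\int K_{t,t'}(s,s')\,ds'\le C$ for all $s>0$ and $\alpha\le t<t'\le\beta$.*
2. *$K_{\alpha,\beta}(s,s')\le C\min(s,1)\,e^{-c(s+s')}$.*
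3. *For each $s'>0$, $K_{\alpha,\beta}(s,s')/e_{\mu_\alpha}(s)\to e_{\mu_\beta}(s')$, uniformly for bounded $s>0$.*

*Proof.* The kernel propagates the equation $\ell\dot U=-H_tU$, where $H_t=-\frac12\partial_s^2+\mu_ts-\mathsf a\mu_t^{2/3}$. The operator $H_t$ is non-negative, has a uniform spectral gap, and annihilates $\mathbf e_t=e_{\mu_t}$. In particular, $\|U\|_2$ is non-increasing.

Write $U=a\,\mathbf e_t+U^\perp$ with $U^\perp\perp\mathbf e_t$. Since $\langle\mathbf e,\dot{\mathbf e}\rangle=0$,
$$\dot a=\langle U^\perp,\dot{\mathbf e}\rangle,\qquad \tfrac12\tfrac d{dt}\|U^\perp\|_2^2\le-\tfrac c\ell\|U^\perp\|_2^2+C|a|\,\|U^\perp\|_2.$$
It follows that the propagator is a contraction of $L^2$, and that in operator norm
$$K_{t,t'}=\mathbf e_t\otimes\mathbf e_{t'}+O\big(\ell+e^{-c(t'-t)/\ell}\big).\tag{21}$$

Over a time $\ell$, the kernel $K_{t,t+\ell}$ lies, up to factors $1+O(\ell)$, between the kernels with the constant coefficients $\mu_t\pm C\ell$. These are symmetric. They are bounded by a constant times the Dirichlet heat kernel at time $1$. They are also bounded by a constant times the kernel on the whole line with the same linear potential, hence by $Ce^{-c(s+s')}$. Therefore
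$$\|K_{t,t+\ell}(s,\cdot)\|_2+\|K_{t,t+\ell}(\cdot,s)\|_2\le C\min(s,1)\,e^{-cs}.$$
The same comparison gives $\langle K_{t,t+\ell}(s,\cdot),\mathbf e_{t+\ell}\rangle=(1+o(1))\,\mathbf e_t(s)$ uniformly for bounded $s$, and likewise in the other variable.

Now write $K_{t,t'}=K_{t,t+\ell}\,K_{t+\ell,t'-\ell}\,K_{t'-\ell,t'}$. The contraction property gives item 2 for all $t'-t\ge2\ell$. This implies item 1, which is trivial for shorter times. Item 3 follows from (21). ∎

### 3.2 The tilted normal coordinate

Let $\gamma$ satisfy (8), [R1] and [R2] on $[0,T]$, and set $g=r(\gamma)$. The components of $(0,T]\setminus\mathcal C$ are called *gaps*. If $\alpha_i>0$, let $L_i$ be the length of the gap that ends at $\alpha_i$.

In a gap, close to $\partial\Omega$, $\ddot g$ equals the right-hand side of (9). Hence, at a junction $t_*$ between a gap and an arc,
$$g(t)\sim\tfrac12\mu_{t_*}(t-t_*)^2\quad\text{as }t\to t_*\text{ in the gap}.\tag{22}$$
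If $0\notin\mathcal C$, then $g(t)\sim\mathsf v t$ at $0$, where $\mathsf v=|\dot\gamma_0\cdot n|$.

Fix $\theta\in(0,1]$, and let $\omega$ be a Brownian motion started at $\theta\sqrt h$. Define
$$Z_h=\mathbb E\Big[\exp\Big(-\frac1{\sqrt h}\int_{\mathcal C}\mu_t\,\omega_t\,dt\Big);\ g+\sqrt h\,\omega>0\text{ on }[0,T]\Big].$$
Let $\mathbb Q_h$ be the law of $\omega$, tilted by this weight and normalized.

Write $\omega=\omega^0+\omega^1$. Here $\omega^1$ is continuous and equals $\omega$ on $\{0\}\cup\mathcal C$. It is constant on the last gap and affine on the others. Before tilting, $\omega^0$ is independent of $\omega^1$. Its law $\mathbb Q^0$ is that of a process vanishing on $\{0\}\cup\mathcal C$, made of a Brownian motion on the last gap and independent Brownian bridges on the others.

**Proposition 8.** *Let $c_\theta=(1-e^{-2\mathsf v\theta})/(2\mathsf v\theta)$ if $0\notin\mathcal C$, and $c_\theta=1$ otherwise. As $h\to0$:*

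1. *$Z_h\sim2\theta\,c_\theta\,\mathcal B_h\,e^{-\Theta/\ell}\prod_{\alpha_i>0}L_i^{-1/2}$.*
2. *Under $\mathbb Q_h$, the law of $\omega^0$ converges weakly to $\mathbb Q^0$, and its density with respect to $\mathbb Q^0$ is uniformly bounded.*
3. *Under $\mathbb Q_h$, $\|\omega^1\|\to0$ in probability. For every $M>0$ there is $\delta>0$ such that $\mathbb E_{\mathbb Q_h}[e^{M\|\omega^1\|^2};\sqrt h\|\omega^1\|\le\delta]$ is bounded.*

*Proof.* **Step 1. Items 1 and 2.** On each arc, $h^{-1/6}\omega$ is the process of Lemma 7. Let $s_i$ and $s_i'$ be its values at $\alpha_i$ and $\beta_i$. If $0\in\mathcal C$, then $s_1=\theta\ell$ is fixed.

For $\alpha_i>0$, let $\pi_i$ be the density of $s_i$ given the value of $\omega$ at the start of the preceding gap. It is bounded by $h^{1/6}(2\pi L_i)^{-1/2}$, and it is equivalent to this quantity when the variables are fixed. For a bounded measurable functional $G$, the Markov property gives
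$$Z_h\,\mathbb E_{\mathbb Q_h}G(\omega^0)=e^{-\Theta/\ell}\int\prod_iK_{\alpha_i,\beta_i}(s_i,s_i')\prod_{\alpha_i>0}\pi_i\;\;\mathbb E_{\mathbb Q^0}\big[G(\omega^0);\,\mathcal E_h\big]\,ds\,ds'.\tag{23}$$
Here $\mathcal E_h$ is the event that $g+\sqrt h(\omega^0+\omega^1)>0$ on the gaps.

Fix $(s,s')$. Under $\mathbb Q^0$, consider the processes of $u\ge0$
$$h^{-1/6}\omega^0(\beta_i+\ell u),\qquad h^{-1/6}\omega^0(\alpha_i-\ell u)\ \ (\alpha_i>0),\qquad h^{-1/2}\omega^0(hu)\ \ (\text{if }0\notin\mathcal C).$$
Jointly with $\omega^0$, they converge to independent Brownian motions that are independent of $\omega^0$. This is checked on the covariances. At these scales, $\omega^1$ converges to the constants $s_i'$, $s_i$ and $\theta$. The barrier converges to the parabola given by (22), or to the line $\mathsf vu$.

Since $\omega^1\ge0$, Gaussian bounds on dyadic intervals show that the constraint fails outside the windows $u\le u_0$ with a probability that tends to $0$ as $u_0\to\infty$, uniformly in $h$. For continuous $G$, we conclude that
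$$\mathbb E_{\mathbb Q^0}[G;\mathcal E_h]\longrightarrow\mathbb E_{\mathbb Q^0}[G]\;\prod_{\alpha_i>0}F_{\mu_{\alpha_i}}(s_i)\;\prod_iF_{\mu_{\beta_i}}(s_i'),$$
with an additional factor $1-e^{-2\mathsf v\theta}$ if $0\notin\mathcal C$.

Lemma 7 allows us to use dominated convergence in (23). By Lemma 6, each junction contributes $\kappa\mu^{-1/6}$. If $0\in\mathcal C$, the starting point contributes $e_{\mu_0}(\theta\ell)\sim\theta\ell\sqrt{2\mu_0}$. This proves item 1 and the weak convergence.

For $G\ge0$, drop $\mathcal E_h$ in (23) and use item 2 of Lemma 7. The right-hand side is then at most $C_\theta Z_h\,\mathbb E_{\mathbb Q^0}G$, which is the bound on the density.

**Step 2. Item 3.** We may assume that $\mathcal C\ne\emptyset$. Let $\bar s=\max_{\mathcal C}h^{-1/6}\omega$ and $1\le a\le c\ell^{-2}$. Cut the arcs into intervals of length between $\ell\sqrt a$ and $2\ell\sqrt a$.

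Suppose that $h^{-1/6}\omega$ reaches $a$ during one of these intervals. Either it stays above $a/2$ there, and its weight on the interval is at most $e^{-ca^{3/2}}$. Or it oscillates by at least $a/2$, which has probability at most $Ce^{-ca^{3/2}}$. Item 1 of Lemma 7 bounds the contribution of the rest of $\mathcal C$. Summing over the intervals and using $Z_h\ge h^Ce^{-\Theta/\ell}$, we obtain
$$\mathbb Q_h(\bar s\ge a)\le h^{-C}\exp\big(C\sqrt a-ca^{3/2}\big).\tag{24}$$

Now $\|\omega^1\|=\max(\theta\sqrt h,\,h^{1/6}\bar s)$. On $\{\bar s\le\ln(1/h)\}$, this tends to $0$ uniformly. On $\{\sqrt h\|\omega^1\|\le\delta\}$, we have $\bar s\le\delta\ell^{-2}$, and hence $M(h^{1/6}\bar s)^2\le M\sqrt\delta\,\bar s^{3/2}$. For small $\delta$, (24) shows that the event $\{\bar s>\ln(1/h)\}$ contributes $o(1)$, both to the probability and to the expectation in item 3. ∎

## 4. The contribution of a regular path

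Let $\Phi$ be a smooth function on $D$. In this section, $\gamma:[0,T]\to\overline\Omega$ joins $z\in\partial\Omega$ to a point of $D$. It satisfies (8), $p_T=\nabla\Phi(\gamma_T)$ and [R1]–[R3], with $\Phi$ in place of $V$ in (10).

### 4.1 Coordinates and statement

We choose hypersurfaces $\Xi_t\ni\gamma_t$ that coincide with the level sets $\{r=g(t)\}$ when $t$ is close to $\{0\}\cup\mathcal C$. To construct them, write these level sets as graphs in an orthonormal frame $\Lambda_t$ whose first vector is $\nabla r(\gamma_t)$. Then extend $\Lambda_t$ to $[0,T]$, and cut off the graph functions in time.

Let $x_1=\zeta(t,y)$ be the signed distance from $y$ to $\Xi_t$. Let $x'$ be the last $d-1$ coordinates, in the frame $(\gamma_t,\Lambda_t)$, of the projection of $y$ on $\Xi_t$. The coordinates $x=(x_1,x')$ are smooth in $y$, and $C^1$ and piecewise smooth in $t$. They satisfy
$$y=\gamma_t+\Lambda_tx+O(|x|^2),\qquad|\nabla\zeta|=1,\qquad\nabla\zeta\cdot\nabla x'=0.$$
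For $t$ close to $\{0\}\cup\mathcal C$, we have $\zeta=r-g(t)$.

Let $\mathcal T_\delta$ be the open tube of paths whose coordinates satisfy $\|x\|<\delta$. For small $\delta$, a path of $\mathcal T_\delta$ stays in $\Omega$ if and only if $g+x_1>0$ on $[0,T]$. Define
$$u_h(y)=\mathbb E_y\Big[e^{-\int_0^T\operatorname{div}b(Y)}\,R(Y_T)\,e^{-\Phi(Y_T)/h};\ \tau_Y>T,\ Y\in\mathcal T_\delta\Big],$$
$$\mathcal N_h=R(\gamma_T)\,\exp\Big(-\mathrm{f.p.}\!\int_0^T\sigma\Big)\,\mathcal B_h\,\exp\Big(-\frac{S_T(\gamma)+\Phi(\gamma_T)}h-\frac\Theta\ell\Big).$$

**Proposition 9.** *For $z'\in\partial\Omega$ near $z$, let $\sqrt h\,v$ be the orthogonal projection of $z'-z$ on $T_z\partial\Omega$. Put*
$$U_h=\mathcal N_h^{-1}\,e^{p_0\cdot(z'-z)/h}\;u_h\big(z'-\theta h\,n(z')\big).$$
*Let $\varepsilon>0$. For all sufficiently small $\delta$ and each fixed $\theta\in(0,1]$:*

1. *$U_h\le C\exp\big(-\frac12P_0(v,v)+\varepsilon|v|^2\big)$.*
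2. *For bounded $v$, $U_h=2\theta\,(1+O(\theta)+o(1))\exp\big(-\frac12P_0(v,v)\big)$, where the $O(\theta)$ is uniform in $h$.*

*If $\mathcal C=\emptyset$, this remains true when $(z,\Phi,\gamma)$ depends on $h$ and converges in $C^\infty$ to a triple satisfying the assumptions.*

### 4.2 Proof of Proposition 9

**Step 1. The phase.** Define $\phi_h(t,y)$ near $\gamma_t$ by prescribing its values on $\Xi_t$ and its derivative along the normals to $\Xi_t$:
$$\phi_h=\Phi(\gamma_T)+\frac12\int_t^T|p|^2+p_t\cdot(y-\gamma_t)\ \text{ on }\Xi_t,\qquad\nabla\zeta\cdot\nabla\phi_h=\partial_t\zeta-b\cdot\nabla\zeta+\tfrac h2\Delta\zeta.\tag{25}$$
Then $\phi_h=\phi+h\phi^1$, where $\phi$ and $\phi^1$ do not depend on $h$ and $\phi^1=0$ on $\Xi_t$. These functions are continuous and piecewise smooth in $t$.

Differentiating $\zeta(t,\gamma_t)=0$ shows that $\nabla\phi(t,\gamma_t)=p_t$. Let $\Pi_t=\nabla^2\phi(t,\gamma_t)$. By the first condition in (25), $\Pi_t$ vanishes on $T_{\gamma_t}\Xi_t\times T_{\gamma_t}\Xi_t$. For $t\in\mathcal C$, the second condition reads $\nabla r\cdot(b+\nabla\phi)=0$. Differentiating it along $\nabla r$ gives
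$$\Pi_t(n,n)=-\,n\cdot Db(\gamma_t)\,n\qquad(t\in\mathcal C).\tag{26}$$

Set $\mathcal H[\phi]=-\partial_t\phi+\frac12|\nabla\phi|^2+b\cdot\nabla\phi$. Differentiating $\phi(t,\gamma_t)$ and $\nabla\phi(t,\gamma_t)$ in time and using (8), we find at the point $\gamma_t$
$$\mathcal H[\phi]=0,\qquad\nabla\mathcal H[\phi]=-\dot p+Db^\top p=-\mu\nabla\zeta.$$
The term of order $h$ in $\mathcal H[\phi_h]$ equals $-\frac d{dt}\phi^1(t,\gamma_t)=0$ at $\gamma_t$. Hence there are quadratic forms $q_t$ and $\bar q$ such that
$$\begin{aligned}\mathcal H[\phi_h]&=-\mu_tx_1+\tfrac12q_t(x)+O(|x|^3+h|x|+h^2),\\ \Phi-\phi_h(T,\cdot)&=\tfrac12\bar q(x)+O(|x|^3+h|x|).\end{aligned}\tag{27}$$
For a path $x$, put $\mathcal Q_t(x)=\bar q(x_T)-\int_t^Tq_s(x_s)\,ds$.

**Step 2. Exact factorization.** By Girsanov's theorem, we change the drift of $Y$ to $-b-\nabla\phi_h$ inside the tube. Itô's formula for $\phi_h(t,Y_t)$ removes the stochastic integral from the density. This gives
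$$u_h(y)=e^{-\phi_h(0,y)/h}\;\mathbb E\Big[\exp\Big(-\frac1h\int_{\mathcal C}\mu\,x_1+\mathcal R_h\Big);\ g+x_1>0,\ \|x\|<\delta\Big],$$
where $x$ denotes the coordinates of $Y$, and
$$\mathcal R_h=\ln R(Y_T)-\frac{(\Phi-\phi_h(T,\cdot))(Y_T)}h+\int_0^T\Big(\frac{\mathcal H[\phi_h]+\mu x_1}h-\frac12\Delta\phi_h-\operatorname{div}b\Big)(t,Y_t)\,dt.$$

The second condition in (25) says precisely that $x_1$ has no drift under the new law. Since $|\nabla\zeta|=1$ and $\nabla\zeta\cdot\nabla x'=0$, we get, up to the exit from the tube,
$$x_1=\sqrt h\,\omega,\qquad dx'=\big(\Gamma_tx+N_h(t,x)\big)dt+\sqrt h\,\varsigma(t,x)\,dB'.\tag{28}$$
Here $\omega$ and $B'$ are independent Brownian motions, $\Gamma_t$ is a bounded matrix, $N_h=O(|x|^2+h)$ and $\varsigma=\mathrm{Id}+O(|x|)$. For $y=z'-\theta hn(z')$, the initial values are $\omega_0=\theta\sqrt h$ and $x_0'=\sqrt h\,v$. From here on, $v$ is identified with its coordinates in the frame $\Lambda_0$.

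We continue (28) up to time $T$ by replacing $x$, in $N_h$ and $\varsigma$, by its projection on the ball of radius $\delta$. The singular weight and the constraint involve only $\omega$. Therefore
$$u_h(y)=e^{-\phi_h(0,y)/h}\;Z_h\;\mathbb E_h\big[e^{\mathcal R_h};\ \|x\|<\delta\big].\tag{29}$$
Under $\mathbb E_h$, the path $\omega$ has law $\mathbb Q_h$, and $B'$ is an independent Brownian motion. Moreover, by (25),
$$\phi_h(0,y)=S_T(\gamma)+\Phi(\gamma_T)+p_0\cdot(z'-z)+O(\theta h).\tag{30}$$

**Step 3. Linearization.** Let $\hat x$ solve
$$\hat x_1=\omega^0,\qquad d\hat x'=\Gamma_t\hat x\,dt+dB',\qquad\hat x'_0=v.$$
It is a continuous linear function of $(v,\omega^0,B')$. Put
$$\mathsf M_t=\int_0^t(\varsigma-\mathrm{Id})\,dB',\qquad\mathsf E=\|\omega^1\|+\|\mathsf M\|+\sqrt h.$$
Conditionally on $\omega$, the process $\mathsf M$ is a martingale, and its bracket is at most $C\min(\delta,\|x\|)^2$.

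On $\{\|x\|<\delta\}$, for small $\delta$, Gronwall's lemma gives $\|x/\sqrt h-\hat x\|\le C(\mathsf E+\|x\|\,\|\hat x\|)$. Together with (27), this yields
$$\big|\mathcal R_h-\mathcal R^0+\tfrac12\mathcal Q_0(\hat x)\big|\le C\big(\|x\|\,\|\hat x\|^2+\mathsf E\,\|\hat x\|+\mathsf E^2+\|x\|\big),\tag{31}$$
where $\mathcal R^0=\ln R(\gamma_T)-\int_0^T\big(\frac12\operatorname{tr}\Pi_t+\operatorname{div}b(\gamma_t)\big)dt$.

If $v$ is bounded, then $\|x\|/\sqrt h$ is tight, by (28), Gronwall's lemma and Proposition 8. Hence $\|x\|$, $\|\mathsf M\|$ and $\mathsf E$ tend to $0$ in probability. So does the right-hand side of (31).

**Step 4. The Gaussian integral.** For every $H^1$ path $Y$ close to $\gamma$, expanding the square gives
$$\begin{aligned}&\frac12\int_t^T|\dot Y+b|^2+\Phi(Y_T)-\int_t^T\mu\,r(Y)-\phi(t,Y_t)\\&\qquad=\frac12\int_t^T|\dot Y+b+\nabla\phi|^2-\int_t^T\big(\mathcal H[\phi]+\mu\zeta\big)+(\Phi-\phi(T,\cdot))(Y_T).\end{aligned}$$
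Take $Y=\gamma+\epsilon\eta$ with $\eta=\Lambda x$, and compare the terms of order $\epsilon^2$:
$$\int_t^T\big(|\dot x_1|^2+|\dot x'-\Gamma x|^2\big)+\mathcal Q_t(x)=\mathcal I_t(\eta)-\Pi_t(\eta_t,\eta_t).\tag{32}$$

Let $\mathbb E^0$ denote expectation when $\omega^0$ has law $\mathbb Q^0$. The integral in (32) is the squared Cameron–Martin norm for $\hat x$ under $\mathbb E^0$. The Cameron–Martin directions are exactly the admissible variations that vanish at time $0$.

The form $\mathcal Q_0$ is continuous for the supremum norm. It is therefore represented on the Cameron–Martin space by a trace class operator [Ku, §I.4]. By [R3] and (32), the identity plus $q$ times this operator is positive definite for $q$ close to $1$. Diagonalizing the operator and completing the square, we get for such $q$
$$\mathbb E^0e^{-q\mathcal Q_0(\hat x)/2}=C_q\,e^{-m_q(v)/2},\qquad C_q<\infty.\tag{33}$$
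Here $m_q(v)$ is the minimum of the squared norm plus $q\mathcal Q_0$. It is a quadratic form that depends continuously on $q$. Since $\Pi_0$ vanishes on tangent vectors, (32) gives $m_1(v)=P_0(v,v)$.

To compute $C_1$, start $\hat x$ at time $t$ from a point $x\in\Lambda_t^{-1}E_t$. As before, its first coordinate vanishes on $\mathcal C$, is a Brownian motion on the last gap, and is a bridge on the other gaps. Define
$$G_t(x)=\varpi_t(x_1)\;\mathbb E^0_{t,x}\Big[R(\gamma_T)\exp\Big(-\tfrac12\mathcal Q_t(\hat x)-\int_t^T\big(\tfrac12\operatorname{tr}\Pi+\operatorname{div}b\big)\Big)\Big].$$
The factor $\varpi_t$ is a product over the $i$ with $\alpha_i>t$. If $t$ lies inside the gap ending at $\alpha_i$, the $i$-th factor is $(\alpha_i-t)^{-1/2}e^{-x_1^2/(2(\alpha_i-t))}$. Otherwise it is $L_i^{-1/2}$.

Completing the square and using (32) again, we find
$$G_t(x)=G_t(0)\,\exp\big(-\tfrac12(P_t-\Pi_t)(\Lambda_tx,\Lambda_tx)\big).$$
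The factor $\varpi_t$ undoes the conditioning of the bridges. On each gap and each arc, $G$ therefore solves the backward equation
$$\partial_tG+\tfrac12\Delta G+\Gamma_tx\cdot\nabla_{x'}G+\big(\tfrac12q_t-\tfrac12\operatorname{tr}\Pi_t-\operatorname{div}b(\gamma_t)\big)G=0.$$
On the arcs, $x_1=0$ and the Laplacian acts on $x'$ only. Evaluating at $x=0$, and using (26) on the arcs, gives
$$\frac d{dt}\ln G_t(0)=\tfrac12\operatorname{tr}_{E_t}(P_t-\Pi_t)+\tfrac12\operatorname{tr}\Pi_t+\operatorname{div}b(\gamma_t)=\sigma_t.$$

By its definition, $G_t(0)$ equals $R(\gamma_T)$ at $t=T$ and is continuous at each $\beta_i$. As $t\uparrow\alpha_i$, it is equivalent to $(\alpha_i-t)^{-1/2}G_{\alpha_i}(0)$. Hence the finite part exists, and
$$C_1\,e^{\mathcal R^0}\prod_{\alpha_i>0}L_i^{-1/2}=G_0(0)=R(\gamma_T)\,\exp\Big(-\mathrm{f.p.}\!\int_0^T\sigma\Big).\tag{34}$$

**Step 5. Uniform integrability and conclusion.** Let $\varepsilon'>0$. If $\delta$ is small enough, (31) implies that on $\{\|x\|<\delta\}$
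$$\mathcal R_h\le C_{\varepsilon'}-\tfrac12\mathcal Q_0(\hat x)+\varepsilon'\|\hat x\|^2+C_{\varepsilon'}\|\omega^1\|^2+C_{\varepsilon'}\|\mathsf M\|^2.$$
Fix $q>1$ close to $1$. Apply Hölder's inequality under $\mathbb E_h$ to the exponentials of the last four terms. Use the exponent $q^2$ for the first, and a common large exponent for the other three. The four factors are bounded as follows.

- For the first, we use (33) and the bounded density in Proposition 8.
- For the second, we use the same density bound, the inequality $\|\hat x\|\le C(|v|+\|\omega^0\|+\|B'\|)$, and Fernique's theorem. This requires $\varepsilon'$ to be small.
- For the third, we use item 3 of Proposition 8. This requires $\delta$ to be small.
- For the fourth, we use the bound $C\delta^2$ on the bracket of $\mathsf M$, again with $\delta$ small.

We obtain
$$\mathbb E_h\big[e^{q\mathcal R_h};\ \|x\|<\delta\big]^{1/q}\le C\exp\Big(-\frac{m_{q^2}(v)}{2q^2}+C\varepsilon'|v|^2\Big).\tag{35}$$
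Choose first $q$, then $\varepsilon'$, then $\delta$. Then (29), (30), (35) and item 1 of Proposition 8 give item 1.

For bounded $v$, (35) gives uniform integrability. By Step 3, the weak convergence in Proposition 8, and (33),
$$\mathbb E_h\big[e^{\mathcal R_h};\ \|x\|<\delta\big]=(1+o(1))\,C_1\,e^{\mathcal R^0}\,e^{-P_0(v,v)/2}.$$
Insert this in (29), and use (30), (34), Proposition 8 and $c_\theta=1+O(\theta)$. This proves item 2.

Finally, suppose that $\mathcal C=\emptyset$ and that the data converge in $C^\infty$. Then $g$, the coordinates, the phase and the quadratic forms converge as well, and $\mathsf v$ stays bounded below. All the estimates above are thus uniform, and the limits are unchanged. ∎

## 5. Proofs of the main results

### 5.1 Proofs of Theorem 1 and Corollary 2

Apply Proposition 9 to each ray from $z$, with $\Phi=V$. Take $\delta$ so small that the tubes are disjoint and end in $D$.

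By (6) and lower semicontinuity, there is $c>0$ with the following property. Every path in $\overline\Omega$ that starts close enough to $z$ and belongs to none of the tubes satisfies $S_T(\gamma)+V(\gamma_T)\ge V(z)+2c$. We use (18) at time $T$. Outside the tubes we apply Lemma 4 and (19), and inside them we apply (20). For $y$ in a fixed neighborhood of $z$, this gives
$$\rho_h(y)=(2\pi h)^{-d/2}(1+O(h))\sum_\gamma u_h^\gamma(y)+O\big(e^{-(V(z)+c)/h}\big).\tag{36}$$
By (7) and (12), $R(\gamma_T)\exp(-\mathrm{f.p.}\int_0^T\sigma)=\mathcal A(\gamma)$.

Take $y=z-\theta hn(z)$, and apply item 2 of Lemma 4 and item 2 of Proposition 9. Letting first $h\to0$ and then $\theta\to0$ proves Theorem 1.

Under the assumptions of Corollary 2, the equation $r(z')=0$ gives
$$p_0\cdot(z'-z)/h+\tfrac12P_0(v,v)=\tfrac12\mathsf H(v,v)+O(\sqrt h\,|v|^3).$$
The same argument shows that $k_h(z')/k_h(z)\to e^{-\mathsf H(v,v)/2}$ for fixed $v$. Item 1 of Proposition 9, used with one small fixed $\theta$, shows that $k_h(z')/k_h(z)\le Ce^{-c|v|^2}+e^{-c/h}$ on a small neighborhood $\Sigma$ of $z$. Dominated convergence in $v$ gives (15). ∎

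### 5.2 Proof of Theorem 2

**Step 1. The penalized problem is non-degenerate.** The set $\mathcal M$ is compact. Let $(z,\xi)\in\mathcal M$. By (6), a minimizer in (16) is the restriction of a ray, and it satisfies $\gamma_T=\xi$. Since $z$ is illuminated, it solves (8) with $\mu=0$, and its final data are $(\gamma_T,p_T)=(\xi,\nabla V(\xi))$. It is therefore unique.

By transversality, small $C^1$ variations with $\eta_0=0$ keep this path in $\overline\Omega$. Hence $\mathcal I_0(\eta)\ge0$ for all $\eta\in H^1$ with $\eta_0=0$.

The second variation of (16) is $\mathcal I_0(\eta)+|\eta_T|^2$. If it vanishes, then $\eta_T=0$ and $\eta$ minimizes $\mathcal I_0$. So $\eta$ solves the Jacobi equation, with the natural boundary condition $\dot\eta_T+(Db+\nabla^2V)\eta_T=0$. Its Cauchy data at $T$ vanish, and thus $\eta=0$. This proves [R3] for the final cost $\Phi_\xi=V+\frac12|\cdot-\xi|^2$.

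The implicit function theorem now gives a smooth family of solutions to (8) with $\mu=0$, $\gamma_0=z'$ and $p_T=\nabla\Phi_{\xi'}(\gamma_T)$, for $(z',\xi')$ close to $(z,\xi)$. They satisfy [R1] with $\mathcal C=\emptyset$, as well as [R3]. By the Weierstrass sufficient condition, each is the strict minimizer in a fixed uniform neighborhood of $\gamma$. By compactness and the uniqueness at $(z,\xi)$, all global minimizers lie in this neighborhood when $(z',\xi')$ is close enough to $(z,\xi)$. This defines $\mathcal U$ and proves that $W$ and $A$ are smooth on it.

**Step 2. Integration over $\xi$.** In (18), at time $T$, insert the identity
$$1=(2\pi h)^{-d/2}\int e^{-|Y_T-\xi|^2/(2h)}\,d\xi,$$
and take $y=z-\theta hn(z)$ with $z$ close to $K$.

Outside the interior of $\{\chi=1\}$, we have $W(z,\xi)\ge V(z)+2c$. By Lemma 4 and (19), these values of $\xi$ contribute $O(e^{-(V(z)+c)/h})$. Large values of $\xi$ are controlled by the Gaussian factor.

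For $(z,\xi)\in\operatorname{supp}\chi$, the paths outside the tube around the unique minimizer contribute $O(e^{-(W(z,\xi)+c)/h})$. Inside the tube, we apply (20) and Proposition 9 with $\Phi=\Phi_\xi$ and $v=0$. The last assertion of that proposition makes the estimate uniform on $\operatorname{supp}\chi$. Hence
$$\rho_h(y)=2\theta\,(1+O(\theta)+o(1))\,(2\pi h)^{-d}\int\chi A\,e^{-W/h}\,d\xi+O\big(e^{-(V(z)+c)/h}\big).$$
For any ray $\gamma$ from $z$, we have $W(z,\xi)\le V(z)+\frac12|\xi-\gamma_T|^2$. The integral is therefore at least $ch^{d/2}e^{-V(z)/h}$, and the last term is negligible. Item 2 of Lemma 4 gives (17) as $\theta\to0$. ∎

### 5.3 Proof of Corollary 3

**Step 1. The global minima are illuminated.** This step uses only [H1] and [H2]. Let $V_*=\min_{\partial\Omega}V$ and $K=\{z\in\partial\Omega:V(z)=V_*\}$. Let $\gamma$ be a ray from $z\in K$.

Every path in $\mathbb R^d$ from $\partial\Omega$ to $x_0$ has action at least $V_*$, as one sees by keeping the part after its last visit to $\partial\Omega$. So $\gamma$ minimizes the action, without any constraint, among the paths that start on $\partial\Omega$. It is therefore smooth, it solves (8) with $\mu=0$, and $p_0$ is normal to $\partial\Omega$.

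The equation for $p$ is linear and $V_*>0$, so $p$ never vanishes. Thus $V(\gamma_t)$ is strictly decreasing, and $\gamma_t\in\Omega$ for $t>0$. The quantity $\frac12|p|^2+b\cdot p$ is conserved, and it vanishes by (5). Hence $p_0\cdot\dot\gamma_0=-\frac12|p_0|^2\ne0$, so $\dot\gamma_0\cdot n<0$. This shows that $z$ is illuminated.

**Step 2. Resolution of singularities.** Apply Theorem 2 to $K$. By the analytic implicit function theorem, $W$ is analytic on $\mathcal U$. For $\psi\in C^\infty(\partial\Omega)$, set
$$I_h(\psi)=\int\psi(z)\,\chi A\,e^{-(W-V_*)/h}\,d\xi\,dz.$$
By Theorem 2 near $K$, and Lemma 4 away from $K$,
$$\int_{\partial\Omega}\psi\,k_h=(2\pi h)^{-d}\,e^{-V_*/h}\,\big(I_h(\psi)+o(I_h(1))\big).$$

We use the following consequence of Hironaka's theorem [AGV, Ch. 7]. A Laplace integral with a non-negative analytic phase and a smooth compactly supported amplitude has an asymptotic expansion in the functions $h^{\varrho}|\ln h|^N$. The exponents $\varrho$ belong to finitely many increasing arithmetic progressions of rational numbers, and $N$ is a bounded non-negative integer.

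Since $I_h(1)\ge ch^{d}$, the expansion of $I_h(1)$ has a non-zero leading term. This gives the equivalent of $\lambda_h$. Since $|I_h(\psi)|\le I_h(1)\sup|\psi|$, the expansion of $I_h(\psi)$ contains no term of larger order. Hence $I_h(\psi)/I_h(1)$ converges for every smooth $\psi$. As $\partial\Omega$ is compact, the exit distribution converges weakly. ∎

## Main notation used in this work

- $\rho_h$, $\lambda_h$, $k_h$: Section 1.1.
- $S_t$, $V$, $p$, $D$, $T$, $R$: Section 1.3.1.
- $r$, $\mathcal C$, $\mu$, $E_t$, $\mathcal I_t$, $P_t$, $\sigma$, $\Theta$, $\mathcal A$, $\mathcal B_h$: Section 1.3.2.
- $\ell$, $g$, $L_i$, $Z_h$, $\mathbb Q_h$, $\mathbb Q^0$: Section 3.
- $\zeta$, $\Lambda_t$, $\phi_h$, $\Pi_t$, $\mathcal Q_t$: Section 4.
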